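\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{thmp}{Theorem 1$'$}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{n-1}}

\begin{document}
\title[Conformally invariant equations near isolated singularities]{Asymptotic behavior of solutions to general conformally invariant elliptic equations near isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Han, Li and Teixeira showed that an admissible solution to the $\sigma_k$-Yamabe equation in a punctured ball is asymptotic to a radial solution on $\R^n\setminus\{0\}$. We prove this for general conformally invariant equations $f(\lambda(A_g))=1$, with the optimal relative error $O(|x|)$. The function $f$ need not be concave or homogeneous, the equation need not have a divergence structure, and the cone of ellipticity need not be convex or force positive scalar curvature. We also characterize removable singularities and find the next term of the expansion at a complete end. In place of a Pohozaev identity, the proof uses differential inequalities for the maximum and minimum of the solution on spheres, together with a reflection argument that compares successive necks.
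\end{abstract}
\maketitle

\section{Description of the results}

The behavior at an isolated singular point of positive solutions to
\begin{equation}\label{yam}
\Delta u+\frac{n(n-2)}4u^{\frac{n+2}{n-2}}=0
\end{equation}
was determined by Caffarelli, Gidas and Spruck \cite{CGS}. Their theorem has two parts: the solution is asymptotically radial, and it is asymptotic to one particular radial solution. The first part has been known since \cite{Li06} for general conformally invariant equations. Our subject is the second part.

With $t=-\ln|x|$ and $\theta=x/|x|$, write a conformal metric as
\[
g=u^{\frac4{n-2}}|dx|^2=v^{-2}|dx|^2=e^{-2w(t,\theta)}g_0,\qquad g_0=dt^2+d\theta^2,
\]
so that $w=\ln v+t$. The eigenvalues of its Schouten tensor $A_g$ are those of
\[
A[v]=v\nabla^2v-\tfrac12|\nabla v|^2I,
\]
or equivalently those of
\begin{equation}\label{cyl}
e^{2w}\left(\nabla^2w+dw\otimes dw+\tfrac12(1-|\nabla w|^2)g_0-dt^2\right)
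\end{equation}
with respect to $g_0$. They are invariant under M\"obius transformations. We use $v$ and $w$, which also make sense for $n=2$. The equation is
\begin{equation}\label{eq}
f(\lambda(A[v]))=1,\qquad \lambda(A[v])\in\Gamma,\qquad v>0,
\end{equation}
where $f$ is a symmetric function on a cone $\Gamma\subset\R^n$. Solutions are always of class $C^2$. The $\sigma_k$-Yamabe equation is the case $(f,\Gamma)=(\sigma_k^{1/k},\Gamma_k)$, with $\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$. For $k=1$ it is \eqref{yam} up to a constant.

\begin{thmA}[\cite{CGS} for $k=1$, \cite{HLT} for $2\le k\le n$]
Let $n\ge3$, and let $u$ be a smooth solution to the $\sigma_k$-Yamabe equation in a punctured ball. Then $u(x)=u^*(|x|)(1+O(|x|^\alpha))$ for some $\alpha>0$ and some radial solution $u^*$ on $\R^n\setminus\{0\}$.
\end{thmA}

The radial solutions were classified in \cite{CHY}. The term following $u^*$ was found by Korevaar, Mazzeo, Pacard and Schoen \cite{KMPS} for $k=1$, and in \cite{HLT} for $k\le n/2$. Q.~Han, X.~Li and Y.~Li \cite{HLL} obtained expansions to every order at nonremovable singularities for $k<n$; in particular $\alpha=1$ there. For $k=1$ and backgrounds that are not conformally flat, see \cite{HJWXZ}.

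For general $f$, the closest result we know is the following.

\begin{thmB}[\cite{Li06}]
Let $n\ge3$, let $\Gamma_n\subset\Gamma\subset\Gamma_1$ be an open convex symmetric cone, and let $f\in C^1(\Gamma)\cap C^0(\overline\Gamma)$ be symmetric, with $\partial f/\partial\lambda_i>0$ in $\Gamma$ and $f=0$ on $\partial\Gamma$. Then a solution to \eqref{eq} in a punctured ball satisfies $u(x)=O(|x|^{-(n-2)/2})$, and $u(x)=u(y)(1+O(|x|))$ for $|x|=|y|\to0$.
\end{thmB}

The passage from Theorem B to Theorem A in \cite{HLT} uses interior second derivative estimates, which depend on concavity, and a Pohozaev identity, which depends on the divergence structure of $\sigma_k$. We use neither. Our assumptions, for $n\ge2$, are the following.
\begin{enumerate}
\item[(H1)] $\Gamma$ is an open symmetric cone with $\Gamma_n\subset\Gamma$, $\Gamma+\Gamma_n\subset\Gamma$ and $(-1,0,\dots,0)\notin\overline\Gamma$.
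\item[(H2)] $f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)$ is symmetric, $\partial f/\partial\lambda_i>0$ in $\Gamma$, and $f=0$ on $\partial\Gamma$.
\item[(H3)] For each $\lambda\in\Gamma$, $f(s\lambda)>1$ for all large $s$.
\item[(H4)] $\lambda^*:=(1,-1,\dots,-1)\notin\overline\Gamma$.
\end{enumerate}
Every cone in Theorem B satisfies (H1) and (H4), and (H3) holds whenever $f$ is homogeneous of positive degree. Condition (H4) is the sharp condition for the Liouville theorem found by Chu, Li and Li \cite{CLL}. Examples with $n\ge3$ include the quotients $(\sigma_k/\sigma_l)^{1/(k-l)}$, the $\sigma_k$ curvatures of the Ricci tensor, the inhomogeneous function $(1+\sigma_1)\sigma_k$, and the convex function $\sigma_1+\epsilon|\lambda|$ for small $\epsilon>0$.

Rescaling $f$ and $v$, we may assume $f(\frac12,\dots,\frac12)=1$. Then the functions $w=\ln\cosh(t+\tau)$ are solutions, which we call \emph{spherical}. As in \cite{LN14}, define $\mu\in[0,\infty)$ by $(-\mu,1,\dots,1)\in\partial\Gamma$. For $\Gamma_k$ it equals $(n-k)/k$.

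\begin{theorem}\label{main}
Assume (H1)--(H4), and let $w$ be a solution to \eqref{eq} on $(t_0,\infty)\times\Sp$. Then there are a radial solution $\xi(t)$ on $\R\times\Sp$ and a constant $C$ such that
\begin{equation}\label{conc}
|w(t,\theta)-\xi(t)|\le Ce^{-t}\qquad\text{for }t\ge t_0+1.
\end{equation}
Moreover, either $w$ is bounded as $t\to\infty$, or $w\to\infty$ and $\xi$ can be chosen so that
\begin{equation}\label{sand}
\min_\theta w(t,\theta)\le\xi(t)\le\max_\theta w(t,\theta)\qquad\text{for all large }t.
\end{equation}
\end{theorem}

In the variables of Theorem A this reads as follows.

\begin{thmp}
Assume (H1)--(H4) and $n\ge3$. For every solution $u$ to \eqref{eq} in a punctured ball there is a radial solution $u^*$ on $\R^n\setminus\{0\}$ with $u(x)=u^*(|x|)(1+O(|x|))$ as $x\to0$.
\end{thmp}

The rate cannot be improved, and (H4) cannot be dropped.

\begin{proposition}\label{sharp}
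(i) Assume (H1)--(H4). Every radial solution on $\R^n\setminus\{0\}$ has a M\"obius image, singular at $0$ if the solution is, for which $\operatorname{osc}_\theta w(t,\cdot)\ge ce^{-t}$ for large $t$ and some $c>0$.

(ii) Assume (H1)--(H3). Suppose that $\lambda^*\in\Gamma$, or that $\lambda^*\in\partial\Gamma$ and $\inf_\Gamma\partial f/\partial\lambda_i>0$. Then \eqref{eq} has a solution on $\R^n\setminus\{0\}$ with $\operatorname{osc}_\theta w(t,\cdot)\to\infty$ as $t\to\infty$.
\end{proposition}

Call the singularity \emph{removable} if $v$ extends to a positive continuous viscosity solution across $0$.

\begin{corollary}
In Theorem \ref{main}, suppose $\mu>0$. Then the singularity is removable if and only if $\xi$ is spherical. If $\mu>1$ and the singularity is not removable, then $w$ is bounded, so $g$ is complete near $0$. If in addition $f$ is homogeneous, then $\xi$ is periodic or constant.
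\end{corollary}

At a complete end we also obtain the expansion of \cite{KMPS} and \cite{HLT}.

\begin{theorem}\label{next}
In Theorem \ref{main}, suppose that $w$ is bounded as $t\to\infty$. Then $\xi$ can be chosen so that, for some $\beta>1$ and some linear function $Y$,
\[
w(t,\theta)=\xi(t)+e^{-t}(1+\xi'(t))Y(\theta)+O(e^{-\beta t}).
\]
\end{theorem}

\begin{remark}
For the $\sigma_k$ equations themselves, \cite{HLL} gives more terms than we do; the gain here is in the class of equations. We do not know whether (H3) or the last condition in (H1) can be dropped from Theorem \ref{main}. No smoothness is claimed at a removable singularity.
\end{remark}

Here is the idea of the proof. The maximum and the minimum of $w(t,\cdot)$ are a subsolution and a supersolution of the radial ODE, and they differ by $O(e^{-t})$. When $w\to\infty$, the first integral of the ODE is monotone along them in opposite directions, and this traps a radial solution between them. The main difficulty is to exclude an infinite chain of nearly round spheres joined by thinner and thinner necks. The errors $O(e^{-t})$ may be much larger than the first integral of such a chain, so we compare the necks directly by moving planes in the cylinder. When $w$ is bounded, we use the following approximation result. Unlike Theorem 3 of \cite{HLT}, it requires neither an approximate first integral nor a periodic limit.

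\begin{theorem}\label{ode}
Let $G(\xi,p)$ be smooth and even in $p$ on an open subset of $\R^2$ that is symmetric under $p\mapsto-p$. Let $K$ be a compact invariant set for $\xi''=G(\xi,\xi')$. Let $\sigma>0$, and suppose $G_\xi<\sigma^2$ at every equilibrium in $K$. If $\gamma$ is a $C^2$ function with
\[
\operatorname{dist}\big((\gamma,\gamma')(t),K\big)\to0,\qquad \gamma''=G(\gamma,\gamma')+O(e^{-\sigma t})\qquad\text{as }t\to\infty,
\]
then some solution $\xi$, defined for large $t$, satisfies $|\gamma-\xi|+|\gamma'-\xi'|=O(e^{-\sigma t})$.
\end{theorem}

Section 2 extends Theorem B to our cones. Section 3 treats the radial ODE and the two envelopes. Theorem \ref{main} is proved in Section 4, its complements in Section 5, and Theorem \ref{ode} in Section 6.

\section{Preliminary properties of solutions to \eqref{eq}}

Extend $f$ by zero outside $\Gamma$, and put $F(M)=f(\lambda(M))$. Then $F$ is continuous and nondecreasing on all symmetric matrices. On $\{F>0\}=\{\lambda(M)\in\Gamma\}$ it is smooth, with positive definite derivative. A continuous $v$ is a viscosity solution if $F(A[\chi])\ge1$ wherever a $C^2$ function $\chi$ touches $v$ from above, and $F(A[\chi])\le1$ wherever it touches from below.

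For radial $w=\zeta(t)$, the eigenvalues of \eqref{cyl} are $(a,b,\dots,b)$, where
\begin{equation}\label{ab}
b=\tfrac12e^{2\zeta}(1-\zeta'^2),\qquad a=e^{2\zeta}\zeta''-b .
\end{equation}
For $\eta\in\R^n$ we shall use the M\"obius image
\[
v^\eta(x)=D(x)\,v\Big(\frac{x+|x|^2\eta}{D(x)}\Big),\qquad D(x)=1+2\eta\cdot x+|\eta|^2|x|^2 .
\]
If $\chi$ is $C^1$ and positive near $0$, then $\nabla\chi^\eta(0)=\nabla\chi(0)+2\chi(0)\eta$. So $\eta$ can be chosen to make this gradient vanish.

We start with Hopf's lemma, in a form that requires no regularity of $v$ at the boundary.

\begin{lemma}\label{hopf}
Let $v$ be a solution in $B=B_R(x_0)$, and let $\chi\in C^2(\overline B)$ be positive. Suppose either that $v<\chi$ and $0<F(A[\chi])\le1$, or that $v>\chi$ and $F(A[\chi])\ge1$, the conditions on $\chi$ holding on $\overline B$. Then
\[
|v-\chi|\ge c\,(R-|x-x_0|)\quad\text{in }B.
\]
Here $c>0$ depends only on $f$, $R$, $\|\chi\|_{C^2}$, and positive lower bounds for $\chi$, for $F(A[\chi])$, and for $|v-\chi|$ on $\overline B_{R/2}(x_0)$.
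\end{lemma}

\begin{proof}
Consider the first case; the second follows by reversing signs. Put $z=x-x_0$ and $E=e^{-\alpha|z|^2}$. We claim that $v\le\chi-\epsilon(E-e^{-\alpha R^2})$ for $R/2<|z|<R$, if $\alpha$ is large and then $\epsilon$ is small.

Otherwise the difference of the two sides has a positive interior maximum. At that point $0<\chi-v<\epsilon E$, $\nabla v=\nabla\chi-\epsilon\nabla E$ and $\nabla^2v\le\nabla^2\chi-\epsilon\nabla^2E$. Hence, if $\epsilon\le\min\{1/\alpha,\frac12\min\chi\}$,
\[
A[v]\le A[\chi]-\epsilon EN,\qquad N=2\alpha^2(\min\chi)\,z\otimes z-C\alpha I,
\]
with $C$ independent of $\alpha\ge1$. For large $\alpha$ we have $DF(A[\chi])\cdot N\ge1$. For small $\epsilon$ it follows that $F(A[v])<F(A[\chi])\le1$, a contradiction.
\end{proof}

In particular, the strong maximum principle and the usual Hopf lemma hold for pairs of solutions. The next lemma replaces superharmonicity. Results of this type are in \cite{Li06}, \cite{CLN} and \cite{CLL}.

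\begin{lemma}\label{point}
Let $v$ be a solution in a punctured ball about $0$.

(i) The function $r\mapsto\max_{|x|=r}v$ is nondecreasing.

(ii) Let $\chi$ be $C^2$ and positive near $0$, with $0<F(A[\chi])\le1$. If $v<\chi$ in a punctured neighborhood of $0$, then $\limsup_{x\to0}v<\chi(0)$.
\end{lemma}

\begin{proof}
(i) If not, then $\max_\theta w(t_2,\cdot)-\max_\theta w(t_1,\cdot)>t_2-t_1$ for some $t_1<t_2$. By (H4), $(1+2\kappa,-1,\dots,-1)\notin\Gamma$ for some $\kappa>0$. Let
\[
\zeta(t)=-\kappa^{-1}\ln\sinh\kappa(\tau-t),\qquad t<\tau.
\]
Then $\zeta'>1$ and $\zeta''=\kappa(\zeta'^2-1)$. By \eqref{ab}, the eigenvalues of $\zeta$ plus any constant are a positive multiple of $(1+2\kappa,-1,\dots,-1)$. As $\tau\to\infty$, $\zeta(t_2)-\zeta(t_1)\to t_2-t_1$. Also $\zeta\to\infty$ as $t\to\tau$. So for large $\tau$, $w-\zeta$ has an interior maximum in $(t_1,\tau)\times\Sp$. This is impossible.

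(ii) Apply Lemma \ref{hopf} to all balls $B_R(x_0)$ with $|x_0|=R$, for a fixed small $R$. This gives $v\le\chi-c|x|$ near $0$. Choose $\eta$ with $\nabla\chi^\eta(0)=0$. Then $\max_{|x|=r}v^\eta<\chi(0)$ for small $r$, and (i) applied to $v^\eta$ finishes the proof.
\end{proof}

The following extension of Theorem B is proved by moving spheres, following \cite{LL} and \cite{Li06}.

\begin{proposition}\label{sym}
Under the hypotheses of Theorem \ref{main}, for large $t$,
\[
w\ge-C,\qquad |\nabla_\theta w|\le Ce^{-t},\qquad -1\le w_t\le1+Ce^{-t}.
\]
\end{proposition}

\begin{proof}
After a dilation, $v$ is a solution in $B_2\setminus\{0\}$. By Lemma \ref{point}, $v\le\Lambda:=\max_{\partial B_1}v$ in $B_1\setminus\{0\}$. Define
\[
v_{x,\rho}(y)=\frac{|y-x|^2}{\rho^2}\,v(y^*),\qquad y^*=x+\frac{\rho^2(y-x)}{|y-x|^2}.
\]

\emph{Step 1. Let $0<\rho_0\le|x|\le\frac12$, and suppose $v_{x,\rho}>\Lambda$ on $\partial B_1$ for all $\rho<\rho_0$. Then}
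\begin{equation}\label{grad}
\nabla v(y)\cdot(y-x)\le v(y)\qquad\text{for }|y-x|<\rho_0 .
\end{equation}
We show that $v_{x,\rho}\ge v$ in $B_1\setminus(B_\rho(x)\cup\{0\})$ for all $\rho<\rho_0$. Differentiating this at $\partial B_\rho(x)$ gives \eqref{grad}.

There is $r_0>0$ such that $s\mapsto v(x+s\omega)/s$ decreases on $(0,r_0]$ for every unit vector $\omega$. This gives the inequality for $\rho\le|y-x|\le r_0$. For small $\rho$ we have $v_{x,\rho}\ge\Lambda$ when $|y-x|\ge r_0$. So the inequality holds for all small $\rho$.

Suppose it holds at some $\rho<\rho_0$. It is strict on $\partial B_1$, hence in the interior by the strong maximum principle. The normal derivatives differ on $\partial B_\rho(x)$ by Hopf's lemma. Since $\rho<|x|$, the function $v_{x,\rho}$ is a solution near $0$, and $v_{x,\rho}-v$ has a positive lower bound near $0$ by Lemma \ref{point}(ii). Hence the inequality persists for slightly larger $\rho$, and so for all $\rho<\rho_0$.

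\emph{Step 2. We have $v(x)\ge c_0|x|$ in $B_1\setminus\{0\}$ for some $c_0>0$.} Otherwise $|x_j|/v(x_j)\to\infty$ for some $x_j\to0$. Let $y_j$ maximize $(\frac12|x_j|-|y-x_j|)/v(y)$ on $B_{|x_j|/2}(x_j)$. Put $d_j=\frac12|x_j|-|y_j-x_j|$ and $\epsilon_j=v(y_j)$. Then $d_j/\epsilon_j\to\infty$, $\epsilon_j\to0$, and $v\ge\epsilon_j/2$ on $B_{d_j/2}(y_j)$. Let
\[
\rho_j=\min\{d_j/4,\ (\epsilon_j/(8\Lambda))^{1/2}\},\qquad\text{so that }\rho_j/\epsilon_j\to\infty.
\]
Step 1 applies with $\rho_0=\rho_j$ to every $x\in B_{\rho_j}(y_j)$. Thus $|\nabla\ln v|\le2/\rho_j$ on $B_{\rho_j/2}(y_j)$, and $v<3\epsilon_j$ on its closure. The function $v-12\epsilon_j\rho_j^{-2}|y-y_j|^2$ therefore has an interior maximum in this ball. At that point $A[v]\le72(\epsilon_j/\rho_j)^2I$, which contradicts \eqref{eq} for large $j$.

\emph{Step 3.} Fix $\epsilon<\min\{\frac14,c_0/(8\Lambda)\}$. If $\rho<|x|\le\epsilon$ and $|y|=1$, then $|y^*|\ge|x|/2$, so $v_{x,\rho}(y)\ge c_0/(8|x|)>\Lambda$. Hence \eqref{grad} holds whenever $|y-x|<|x|\le\epsilon$.

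Let $0<|y|\le\epsilon/2$. Take $x=y-\frac\epsilon2\omega$, where $\omega$ is either a unit vector orthogonal to $y$ or $\omega=-y/|y|$. This gives $\partial_\omega\ln v(y)\le2/\epsilon$. Taking $x=sy$ and letting $s\downarrow\frac12$ gives $y\cdot\nabla\ln v(y)\le2$. These inequalities and Step 2 are the asserted bounds on $w=\ln v+t$.
\end{proof}

\section{Radial solutions and radial envelopes}

For $b\ge\frac12$ there is a unique $\varphi(b)\in(-\mu b,\frac12]$ with $f(\varphi(b),b,\dots,b)=1$. The function $\varphi$ is smooth on a neighborhood of $[\frac12,\infty)$, and
\[
\varphi'<0,\qquad\varphi(\tfrac12)=\tfrac12,\qquad\varphi'(\tfrac12)=1-n,\qquad\lim_{b\to\infty}\varphi(b)/b=-\mu .
\]
The limit follows from (H3). On the region
\[
P=\{(\xi,p):b\ge\tfrac12\},\qquad b=\tfrac12e^{2\xi}(1-p^2),
\]
the radial form of \eqref{eq} is
\begin{equation}\label{rad}
\xi''=G(\xi,\xi'),\qquad G(\xi,p)=e^{-2\xi}(b+\varphi(b)).
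\end{equation}
We record that
\begin{equation}\label{dG}
G_p=-p(1+\varphi'(b)),\qquad G_\xi=(1-p^2)(1+\varphi'(b))-2G .
\end{equation}
The boundary of $P$ is the spherical orbit, so $P$ is invariant. On $P$ we have $\xi\ge0$ and $|p|<1$, and $P\cap\{\xi\le C\}$ is compact. Hence solutions in $P$ exist for all $t\in\R$.

Define
\[
\Phi(b)=\exp\int_1^b\frac{n\,ds}{s-\varphi(s)},\qquad H(\xi,p)=e^{-n\xi}\Phi(b).
\]
Then $\Phi$ extends smoothly to $b=\frac12$, with $\Phi(\frac12)=0$ and $\Phi'>0$, and
\begin{equation}\label{Phi}
\Phi(b)=b^{\frac n{1+\mu}+o(1)}\qquad\text{as }b\to\infty .
\end{equation}
By \eqref{ab}, every $C^2$ function $\zeta$ satisfies
\begin{equation}\label{dH}
b'=(b-a)\zeta',\qquad\frac d{dt}H(\zeta,\zeta')=e^{-n\zeta}\Phi'(b)(\varphi(b)-a)\zeta',
\end{equation}
the second identity holding in $P$. So $H$ is a first integral of \eqref{rad}; for $\sigma_k$ it is a multiple of the one in \cite{CHY}. It is strictly decreasing in $|p|$, and $H_\xi(\xi,0)$ has the sign of $G(\xi,0)$. There are two regimes.

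\begin{itemize}
\item If $\mu\le1$, then $G>0$. Every solution in $P$ is strictly convex and tends to $+\infty$ at both ends. Each value of $H$ corresponds to one orbit.
\item If $\mu>1$, then $H(\xi,0)\to0$ as $\xi\to\infty$, by \eqref{Phi}. So every nonspherical solution in $P$ is bounded.
\end{itemize}

Now let $w$ be as in Theorem \ref{main}, and put
\[
w_+(t)=\max_\theta w(t,\theta),\qquad w_-(t)=\min_\theta w(t,\theta).
\]
Since $w\in C^2$, $w_+$ is locally semiconvex and $w_-$ is locally semiconcave. Let $p_\pm$ be their right derivatives. Define $b_\pm$ everywhere, and $a_\pm$ almost everywhere, by \eqref{ab}. By Lemma \ref{point}(i) and Proposition \ref{sym}, for large $t$,
\begin{equation}\label{gap}
0\le w_+-w_-\le Ce^{-t},\qquad|p_+|\le1,\qquad|p_-|\le2 .
\end{equation}
A function of $t$ that touches $w_+$ from above also touches $w$ from above, and likewise for $w_-$ from below. Therefore
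\begin{equation}\label{env}
f(a_+,b_+,\dots,b_+)\ge1\ge f(a_-,b_-,\dots,b_-)
\end{equation}
in the viscosity sense, and hence almost everywhere.

For semiconvex $\zeta$, the singular part of $\zeta''$ is nonnegative. So on an interval where $\zeta'\ge0$, the identities \eqref{dH} hold with $\le$ in the sense of measures. For semiconcave $\zeta$ they hold with $\ge$.

\begin{lemma}\label{mono}
(i) Let $\zeta$ be locally semiconvex on a half-line $[T,\infty)$, with right derivative $|p|\le1$, and suppose $f(a,b,\dots,b)\ge1$ a.e. Then $\zeta''\ge-\mu/2$, and $\zeta$ is convex if $\mu\le1$. Moreover $b\ge\frac12$ wherever $p\ge0$, and $H(\zeta,p)$ is nonincreasing on every interval where $p\ge0$.

(ii) If $p_-\ge0$ on $[t_1,\infty)$ and $b_-(t_1)>\frac12$, then $b_->\frac12$ on $[t_1,\infty)$, and $H(w_-,p_-)$ is nondecreasing there.
\end{lemma}

\begin{proof}
(i) Since $b\ge0$ and $(a,b,\dots,b)\in\Gamma$, we have $a\ge-\mu b$. Hence $\zeta''\ge\frac12(1-\mu)(1-p^2)$, which gives the first two assertions.

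Suppose $p(t_1)\ge0$ and $b(t_1)<\frac12$. As long as $b<\frac12$ we have $a>\frac12$ a.e. So $\zeta$ is strictly convex, $p>0$ after $t_1$, and $db\le-(\frac12-b)\,d\zeta$. Thus $b$ decreases and stays below $\frac12$ for all later times. Then $\zeta\to\infty$ and $b\to-\infty$, contradicting $b\ge0$. The last assertion follows from \eqref{dH}, because $a\ge\varphi(b)$ when $b\ge\frac12$.

(ii) While $b_->\frac12$, we have $a_-\le\varphi(b_-)<b_-$. So $b_-$ and $H$ are nondecreasing by \eqref{dH}.
\end{proof}

The only nonlinear regularity result we need is the small perturbation theorem, which was used for \eqref{eq} in \cite{LNW}.

\begin{thmC}[Savin \cite{Sav}]
Let $\mathcal F(M,q,z,x)$ be continuous and nondecreasing in the symmetric matrix $M$, with $\mathcal F(0,0,0,x)=0$ for $x\in\overline B_1$. Suppose that $\mathcal F$ is smooth, with $\partial\mathcal F/\partial M$ positive definite, near $\{(0,0,0)\}\times\overline B_1$. Given $\alpha\in(0,1)$, there is $c>0$ such that every viscosity solution to $\mathcal F(\nabla^2z,\nabla z,z,x)=0$ in $B_1$ with $|z|\le c$ satisfies $\|z\|_{C^{2,\alpha}(B_{1/2})}\le1$.
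\end{thmC}

\begin{lemma}\label{limit}
Suppose $t_j\to\infty$ and $w_-(t_j)$ is bounded. Then a subsequence of $w(t_j+\cdot,\cdot)$ is bounded in $C^{2,\alpha}_{loc}(\R\times\Sp)$ and converges in $C^2_{loc}$ to a solution $\xi(t)$ of \eqref{rad} in $P$.
\end{lemma}

\begin{proof}
By \eqref{gap}, a subsequence converges locally uniformly to a function $\xi(t)$ with $|\xi'|\le1$. By Lemma \ref{mono}, $\xi''\ge-\mu/2$. Both viscosity inequalities \eqref{env} pass to $\xi$, so $f(a,b,\dots,b)=1$ a.e. Applying Lemma \ref{mono} to $\xi(t)$ and to $\xi(-t)$ gives $b\ge\frac12$ a.e., and hence for both one-sided derivatives at every point.

If $\zeta$ touches $\xi$ from below, its slope lies between these derivatives. So $\zeta$ has $b\ge\frac12$ and $a\le\varphi(b)\le b$ at the point of contact, which gives $\zeta''\le1$. Thus $\xi-t^2/2$ is concave. It follows that $\xi\in C^{1,1}$, and then that $\xi$ is a smooth solution to \eqref{rad}. Now apply Theorem C, in coordinate balls, to $z=w(t_j+\cdot,\cdot)-\xi$.
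\end{proof}

\section{Proof of Theorem \ref{main}: exploiting the inequalities for the envelopes}

By Proposition \ref{sym}, $w$ is bounded below for large $t$. There are three cases: \emph{(a) $w\to\infty$; (b) $w$ is bounded; (c) neither}. We prove \eqref{sand} in Case (a), which with \eqref{gap} gives \eqref{conc}. We prove \eqref{conc} directly in Case (b), and we show that Case (c) does not occur.

One observation is used in both (a) and (c). If $\mu>1$, then by (H3) there is $\xi_0>1$ such that
\begin{equation}\label{high}
f(-b,b,\dots,b)>1\qquad\text{for }b\ge\tfrac12e^{2(\xi_0-1)} .
\end{equation}
Testing \eqref{env} with constants shows that \emph{$w_-$ has no local minimum with value at least $\xi_0-1$}.

\begin{proof}[Case (a). $w\to\infty$]
We first show that $p_-\ge0$ for large $t$. For $\mu>1$ this follows from the observation just made.

Let $\mu\le1$. Then $w_+$ is convex, so $p_+\ge\delta$ for large $t$ and some $\delta\in(0,\frac12]$. For large $t$, $|p_-|\le\frac12$ implies $b_-\ge\frac12$, and hence $w_-''\le1$. So if $p_-(t_1)\le0$, then $p_-(t)\le t-t_1$ on $[t_1,t_1+\delta]$. This gives $(w_+-w_-)(t_1+\delta)\ge\delta^2/2$, which contradicts \eqref{gap} if $t_1$ is large.

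Next we choose the radial solution. If $\mu>1$, put $h=0$. If $\mu\le1$, Lemma \ref{mono}(i) shows that $H(w_+,p_+)$ is eventually nonincreasing, and we let $h\ge0$ be its limit. Let $\xi_h$ be a solution with $H=h$, let $T_h$ be the inverse of its increasing branch, and put $q_h=\xi_h'\circ T_h$. For $(s,p)\in P$ with $p\ge0$ and $s\ge\min\xi_h$, the number $H(s,p)-h$ has the sign of $q_h(s)-p$. By Lemma \ref{mono}(i),
\begin{equation}\label{up}
p_+\le q_h(w_+)\qquad\text{for large }t.
\end{equation}
We claim that
\begin{equation}\label{down}
p_-\ge q_h(w_-)\qquad\text{for large }t.
\end{equation}
If this fails at a large $t_1$, then $b_-(t_1)>\frac12$ and $h_1:=H(w_-,p_-)(t_1)>h$. By Lemma \ref{mono}(ii), $H(w_-,p_-)\ge h_1$ at all later times. For $\mu>1$ this is impossible, because $H(w_-,0)\to0$. For $\mu\le1$ we have $H(w_+,p_+)<h_1$ for large $t$, so
\[
\frac d{dt}\big(T_{h_1}(w_+)-T_{h_1}(w_-)\big)=\frac{p_+}{q_{h_1}(w_+)}-\frac{p_-}{q_{h_1}(w_-)}>0\quad\text{a.e.}
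\]
But the function being differentiated is nonnegative. It also tends to $0$, by \eqref{gap} and the convexity of $\xi_{h_1}$. This contradiction proves \eqref{down}.

Put $\tau_\pm(t)=T_h(w_\pm(t))-t$. By \eqref{up} and \eqref{down}, $\tau_+$ is nonincreasing and $\tau_-$ is nondecreasing for large $t$. Also $\tau_-\le\tau_+$. So some constant $\tau$ lies between them for all large $t$, and $\xi=\xi_h(\cdot+\tau)$ satisfies \eqref{sand}.
\end{proof}

\begin{proof}[Case (b). $w$ is bounded]
Let $\gamma(t)$ be the mean of $w(t,\cdot)$, and let $\widehat w=w-\gamma$. Let $K$ be the set of limit points of $(\gamma,\gamma')$ as $t\to\infty$. By Lemma \ref{limit}, $K$ is a compact invariant subset of $P$. It lies in the interior of $P$, since the spherical orbit is unbounded. The same lemma shows that on $Z_t=[t-1,t+1]\times\Sp$ the function $w$ is uniformly bounded in $C^{2,\alpha}$, and that its $C^2$ distance from the set of solutions in $K$ tends to $0$.

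Let $O\in O(n)$. For large $t$, the difference $w(t,\theta)-w(t,O\theta)$ therefore satisfies a linear, uniformly elliptic equation with coefficients bounded in $C^\alpha(Z_t)$. Apply the Schauder estimates and \eqref{gap}, and average over $O$. This gives
\begin{equation}\label{hat}
\|\widehat w\|_{C^2(Z_t)}\le Ce^{-t}.
\end{equation}

Now expand \eqref{eq} about $\gamma$ and integrate over $\Sp$. The linear term drops out, because the linearized operator commutes with rotations and $\widehat w$ has mean zero. So the eigenvalues \eqref{ab} of $\gamma$ satisfy $f(a,b,\dots,b)=1+O(e^{-2t})$, that is,
\[
\gamma''=G(\gamma,\gamma')+O(e^{-2t}).
\]
At an equilibrium, \eqref{dG} gives $G_\xi=1+\varphi'(b)<1$. Theorem \ref{ode} with $\sigma=2$ provides a solution $\xi$ with
\begin{equation}\label{mean}
|\gamma-\xi|+|\gamma'-\xi'|+|\gamma''-\xi''|\le Ce^{-2t}.
\end{equation}
Its orbit lies in $P$, so it extends to all of $\R$. Together with \eqref{hat} this proves \eqref{conc}.
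\end{proof}

\begin{proof}[Case (c) does not occur]
If $\mu\le1$, then $w_+$ is convex, so it is either bounded above or tends to $\infty$. Suppose then that $\mu>1$ and $\liminf w_-<\infty=\limsup w_-$. We use moving planes as in \cite{GNN}. A related comparison of the heights of different bubbles appears in \cite{LN17}.

\emph{Step 1: a neck thinner than all earlier ones.} The function $w_-$ has local minima at arbitrarily large times, all with values below $\xi_0-1$. Increase $t_0$ so that $w_+(t_0)<\xi_0$, and so that \eqref{gap}, $w_+-w_-\le1$ and $|w_t|\le2$ hold for $t\ge t_0$.

Consider those components of $\{t>t_0:w_->\xi_0\}$ on which $w_-$ exceeds $\xi_0+1$. They form an infinite sequence of bounded intervals, each of length at least $1$. Let $s_1<s_2<\cdots$ be their left endpoints, so that $\sum e^{-s_j}<\infty$. On the $j$th interval, $w_-$ increases to its maximum $M_j=w_-(c_j)$ and then decreases.

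Put $R_j=\max_{[t_0,s_j]}w_+$. Then $R_j\to\infty$, and by \eqref{gap},
\[
R_{j+1}\le\max\{R_j,\ M_j+Ce^{-s_j}\}.
\]
If $M_j\le R_j$ for all large $j$, the $R_j$ would be bounded. So $M_j>R_j$ along a subsequence, to which we pass. In particular $c_j-s_j\to\infty$.

\emph{Step 2: the neck is preceded by a round sphere.} By Lemma \ref{limit}, we may assume that $w(s_j+\cdot,\cdot)$ converges in $C^2_{loc}$ to a solution $\xi$ in $P$. It satisfies $\xi(0)=\xi_0$ and is nondecreasing on $[0,\infty)$. By \eqref{high} it cannot converge to an equilibrium, so it is unbounded. Hence $\xi=\ln\cosh(t+d)$ for some $d>0$.

Fix a large $j$, and write $s=s_j$ and $c=c_j$. For all $\theta$ we have:
\begin{enumerate}
\item[(1)] $w(s+1,\theta)<w(t',\theta)$ for $s+1<t'\le c$;
\item[(2)] $w(t,\theta)<w(c,\theta)$ for $t_0\le t\le s+1$;
\item[(3)] $w(t_0,\theta)<w(t',\theta)$ for $s\le t'\le c$;
\item[(4)] $w(s-d-1,\theta)>w(s-d,\theta)$, and $s\ge t_0+2d+1$.
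\end{enumerate}
For (1), the $C^1$ convergence gives $w_t>0$ on $[s+1,s+2]\times\Sp$ and $w_-(s+2)>w_+(s+1)$, and $w_-$ increases on $[s,c]$. Property (2) follows from $M_j>R_j$ and $M_j\to\infty$. Property (3) follows from $w_+(t_0)<\xi_0$, and (4) from the form of $\xi$.

\emph{Step 3: reflection.} Let
\[
\Sigma=\{(t,t',\theta):t_0\le t\le s+1,\ t<t'\le c,\ w(t,\theta)\ge w(t',\theta)\},
\]
and let $2\ell=\sup_\Sigma(t+t')$. By (4), $\Sigma$ is not empty and $2\ell-t_0\ge s$. Put
\[
z(t,\theta)=w(2\ell-t,\theta)-w(t,\theta),\qquad t_1=\max\{t_0,2\ell-c\},\qquad t_2=\min\{\ell,s+1\}.
\]
A maximizing sequence in $\Sigma$ subconverges to a point $(\bar t,2\ell-\bar t,\bar\theta)$ with $\bar t\in[t_1,t_2]$ and $z(\bar t,\bar\theta)\le0$. If $\bar t=\ell$, the mean value theorem gives in addition $w_t(\ell,\bar\theta)\le0$.

By (2) or (3), $z>0$ on $\{t=t_1\}$. In particular $t_1<\bar t\le t_2$. For $t\in(t_1,t_2]$ and small $\epsilon>0$, the point $(t,2\ell-t+\epsilon,\theta)$ is not in $\Sigma$, so $z\ge0$. Since $w(2\ell-t,\theta)$ is also a solution, the strong maximum principle gives $z>0$ on $[t_1,t_2)\times\Sp$. Hence $\bar t=t_2$.

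If $\bar t=s+1<\ell$, this contradicts (1). If $\bar t=\ell$, Hopf's lemma gives $z_t(\ell,\bar\theta)<0$, that is, $w_t(\ell,\bar\theta)>0$. This is again a contradiction.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Proofs of Theorem \ref{next}, the Corollary and Proposition \ref{sharp}}

\begin{proof}[Proof of Theorem \ref{next}]
We follow the scheme of \cite{KMPS}, \cite{TZ} and \cite[Section 4]{HLT}. Let $\xi$ be the solution found in Case (b), and let $z=w-\xi$. By \eqref{cyl}, \eqref{hat} and \eqref{mean}, we have $Lz=O(e^{-2t})$, where
\[
L=L_0+q(t)\Delta_\theta,\qquad L_0=\partial_t^2-G_p\partial_t-G_\xi,\qquad q=-\frac{\varphi'(b)}{n-1}.
\]
The coefficients are evaluated along $\xi$, and $q$ lies between two positive constants.

Put $J_\pm=e^{\mp t}(1\pm\xi')$. These functions are comparable to $e^{\mp t}$. A computation using \eqref{dG} gives
\[
L_0J_\pm=(n-1)qJ_\pm,\qquad J_+J_-'-J_+'J_-=2e^{-2\xi}(b-\varphi(b))\ge c>0 .
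\]
Decompose $z$ into spherical harmonics. The mean is $O(e^{-2t})$ by \eqref{mean}. Each coefficient of degree one decays and satisfies $(L_0-(n-1)q)z_1=O(e^{-2t})$. By variation of constants, it is a multiple of $J_+$ plus $O(e^{-2t})$.

Let $z^\perp$ be the remaining part, and put $y(t)=\|z^\perp(t,\cdot)\|_{L^2}$. The eigenvalues of $-\Delta_\theta$ that occur in $z^\perp$ are at least $2n$. So $L_0y-2nqy\ge-Ce^{-2t}$ wherever $y>0$. The bounded function $V=y/J_+$ therefore satisfies
\[
V''+B(t)V'-(n+1)qV\ge-Ce^{-t}\qquad\text{wherever }V>0,
\]
with $B$ bounded. For small $\delta\in(0,1)$, compare $V$ with $C'e^{-\delta t}+\epsilon e^{\delta t}$, where $C'$ is large, and let $\epsilon\to0$. The maximum principle gives $V\le C'e^{-\delta t}$. Since $Lz^\perp=O(e^{-2t})$, interior estimates yield $z^\perp=O(e^{-(1+\delta)t})$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Let $v^*(r)=re^{\xi(-\ln r)}$ be the function of $r=|x|$ that corresponds to a solution $\xi$ in $P$. If $\xi$ is spherical, then $v^*(0)>0$ and $v^*=v^*(0)+O(r^2)$. If $\xi$ is nonspherical and tends to $\infty$, then \eqref{Phi} gives $b=e^{(1+\mu+o(1))\xi}$. Since $\mu>0$,
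\begin{equation}\label{steep}
\frac{dv^*}{dr}=\frac{2be^{-\xi}}{1+\xi'}\to\infty\qquad\text{as }r\to0 .
\end{equation}

Suppose that the solution $\xi$ of Theorem \ref{main} is nonspherical and that $v$ has a positive limit $v(0)$. By \eqref{conc} and \eqref{steep}, $(v(x)-v(0))/|x|\to\infty$. Then $v$ is touched from below at $0$ by $v(0)+k|x|^2$ for every $k$, so it is not a viscosity solution.

Suppose that $\xi$ is spherical. Then $v=v(0)+O(|x|)$ with $v(0)>0$. Let $\chi$ touch $v$ from above at $0$, with $F(A[\chi](0))<1$. Adding a positive multiple of $|x|^2$, we can arrange that $0<F(A[\chi])<1$ near $0$ and that $v<\chi$ for small $x\ne0$. This contradicts Lemma \ref{point}(ii).

Now let $\chi$ touch $v$ from below at $0$, with $F(A[\chi](0))>1$. Subtracting a small multiple of $|x|^2$ and using Lemma \ref{hopf} as before, we get $v\ge\chi+c|x|$ near $0$. Choose $\eta$ with $\nabla\chi^\eta(0)=0$. Then
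\[
\tfrac c2|x|\le v^\eta(x)-v(0)\le C|x|\qquad\text{near }0.
\]
By \eqref{sand} applied to $v^\eta$, some radial solution in $P$ satisfies the same two inequalities. The first inequality shows that it is not spherical, and the second then contradicts \eqref{steep}. So the singularity is removable.

If $\mu>1$, nonspherical solutions in $P$ are bounded, which gives the second assertion. If $f$ is homogeneous, Euler's identity gives $\varphi-b\varphi'>0$, so $\varphi(b)/b$ is strictly decreasing. Then \eqref{rad} has exactly one equilibrium, and $H$ has a strict maximum there. No other orbit can converge to it. Since $G$ is even in $p$, every other bounded orbit is periodic; see the start of Section 6.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
(i) Let $v^*$ correspond to a radial solution $\xi$ on $\R$. By Lemma \ref{point}(i), applied to $v^*$ and to its inversion, $|\xi'|\le1$. By Lemma \ref{mono}, applied to $\xi(\pm t)$, the orbit lies in $P$. So $\xi$ is bounded or eventually increasing, and in both cases $1+\xi'\ge c>0$ for large $t$. For $\eta\ne0$,
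\[
(v^*)^\eta(x)=|x|^2\rho\,e^{\xi(\ln\rho)},\qquad\rho=\big|\,x/|x|^2+\eta\,\big| .
\]
On $\{|x|=r\}$, $\rho$ ranges over $[r^{-1}-|\eta|,r^{-1}+|\eta|]$. Hence $\ln(v^*)^\eta$ oscillates there by at least $2c|\eta|r$.

(ii) The failure of the Liouville theorem when $\lambda^*\in\overline\Gamma$ is due to \cite{CLL}. We construct a nonspherical entire solution and invert it.

There is $C$ such that $f(s+C,-s,\dots,-s)\ge1$ for all $s\ge0$. If $\lambda^*\in\Gamma$, this follows from (H3) and monotonicity. In the other case it follows from
\[
(s+C,-s,\dots,-s)=(s+\tfrac C2)\lambda^*+\tfrac C2(1,\dots,1).
\]
So $f(\psi(s),-s,\dots,-s)=1$ defines a smooth function with $0<\psi(s)\le s+C$. Solve
\[
VV''-\tfrac12V'^2=\psi(\tfrac12V'^2),\qquad V(0)=1,\quad V'(0)=0 .
\]
Then $V$ is even and strictly convex, and $(\ln V)''\le C/V^2\le C$. Hence $V$ exists on $\R$ and tends to $\infty$. The function $V(x_1)$ solves \eqref{eq} on $\R^n$, so $v(x)=|x|^2V(x_1/|x|^2)$ solves it on $\R^n\setminus\{0\}$. The oscillation of $\ln v$ on $\{|x|=r\}$ is $\ln V(1/r)$, which tends to $\infty$ as $r\to0$.
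\end{proof}

\section{Proof of Theorem \ref{ode}}

\begin{proof}
Let $S_t$ be the flow of the equation in the $(\xi,p)$ plane. Choose $0<\kappa<\kappa'<\sigma$ such that $G_\xi<\kappa^2$ at all equilibria in $K$.

Since $G$ is even in $p$, a solution is symmetric about each of its critical points. So a nonconstant solution in $K$ is periodic if it has two critical points. Otherwise it is monotone near $-\infty$ and converges there to an equilibrium.

We claim that $\|DS_{-t}(z)\|=o(e^{\kappa t})$ as $t\to\infty$, for each $z\in K$. At an equilibrium $G_p=0$, so the eigenvalues of the linearization are $\pm\sqrt{G_\xi}$. Their real parts are less than $\kappa$ in absolute value. This proves the claim for equilibria and for orbits that converge to them in backward time. Along a periodic orbit, the trace $G_p(\xi,\xi')$ of the linearized system is odd about a critical point. So the monodromy matrix has determinant $1$. It also has the eigenvalue $1$, so the growth is at most linear. This proves the claim.

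Thus each $z\in K$ has a time $T_z>0$ such that $\|DS_{-T_z}\|<e^{\kappa T_z}$ near $z$. Cover $K$ by finitely many such neighborhoods. By the invariance of $K$ and the chain rule, $\|DS_{-t}\|\le Ce^{\kappa t}$ on $K$ for all $t\ge0$. We can therefore fix $T>0$ and $\delta>0$ such that $S_{-T}$ has Lipschitz constant at most $e^{\kappa'T}$ on every ball of radius $\delta$ centered in $K$.

Put $z_j=(\gamma,\gamma')(jT)$. By Gronwall's inequality,
\[
|S_{-T}(z_{j+1})-z_j|\le Ce^{-\sigma jT}\qquad\text{for large }j.
\]
Let $C'=C/(1-e^{(\kappa'-\sigma)T})$. Take $j_0$ so large that this estimate holds and $\operatorname{dist}(z_j,K)+C'e^{-\sigma jT}<\delta$ for all $j\ge j_0$. For $m\ge j\ge j_0$, set $y_j^m=S_{-(m-j)T}(z_m)$. Downward induction on $j$ shows that these points are defined and that
\[
|y_j^m-z_j|\le e^{\kappa'T}C'e^{-\sigma(j+1)T}+Ce^{-\sigma jT}=C'e^{-\sigma jT}.
\]
Let $m\to\infty$ along a diagonal subsequence. We obtain points $y_j$ with $S_{-T}(y_{j+1})=y_j$ and $|y_j-z_j|\le C'e^{-\sigma jT}$. They lie on the orbit of a single solution $\xi$. Gronwall's inequality on each interval $[jT,(j+1)T]$ then gives the stated estimate.
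\end{proof}

\end{document}
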